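\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{url,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\let\epsilon\varepsilon
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\TIME}{\mathsf{TIME}}
\newcommand{\SPACE}{\mathsf{SPACE}}
\newcommand{\NSPACE}{\mathsf{NSPACE}}
\newcommand{\USPACE}{\mathsf{USPACE}}
\newcommand{\TISP}{\mathsf{TISP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\circeval}{\textsc{CircuitEval}}
\newcommand{\Get}{\textsc{Get}}
\newcommand{\Run}{\textsc{Run}}
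\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\ask}{\mathrm{ask}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\tO}{\tilde O}

\title{Self-Improving Circuit Evaluation\\and a Superpolynomial Time--Space Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The square-root space simulations of Williams (STOC 2025) for Turing machines and of Shalunov for circuits give nearly quadratic time lower bounds for problems in linear space. A superpolynomial bound would separate $\P$ from $\PSPACE$.

We prove an unconditional superpolynomial time lower bound for algorithms whose space exceeds the nondeterministic space of the problem by a polynomial factor: there are constants $a>1$ and $\beta>0$ such that some language in $\NSPACE[n^\beta]$ has no deterministic algorithm running in polynomial time and space $O(n^{a\beta})$. The proof rests on a self-improvement property of circuit evaluation. If size-$s$ circuits can be evaluated in polynomial time and space $s^\alpha$, then they can be evaluated in unambiguous nondeterministic space $\tO(s^{\alpha/(1+\alpha)})$.

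The same method evaluates size-$s$ planar circuits in unambiguous space $\tO(s^{1/3})$ and simulates time-$t$ one-tape Turing machines in unambiguous space $\tO(t^{1/3})$. As a result, some context-sensitive language requires one-tape time $n^{3-\epsilon}$ for every $\epsilon>0$.
\end{abstract}

\section{Introduction}

Our starting point is the following pair of simulations, both built on the tree evaluation procedure of Cook and Mertz~\cite{cookmertz24}.

\begin{theorem}[Williams~\cite{williams25}, Shalunov~\cite{shalunov25}]\label{thm:sqrt}
A multitape Turing machine running in time $t(n)\ge n$ can be simulated in space $O(\sqrt{t\log t})$. A circuit of size $s$ can be evaluated in space $O(\sqrt{s\log s})$.
\end{theorem}

By the space hierarchy theorem, it follows that $\SPACE[n]\not\subseteq\TIME[n^{2-\epsilon}]$. The larger goal is a superpolynomial lower bound, which amounts to $\P\ne\PSPACE$. A natural intermediate goal is to restrict the space of the fast algorithm as well. Write $\TISP[\poly(n),S]$ for the languages decided deterministically in polynomial time and space $O(S)$ simultaneously, and consider the statement
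\[
 \NSPACE[n^\beta]\not\subseteq\TISP[\poly(n),n^{a\beta}].
\]
For $a<1$ it follows from the space hierarchy theorem, and time plays no role. With no bound on $a$ the right side becomes $\P$, and the statement is equivalent to $\P\neq\PSPACE$. To our knowledge it was not known for any $a\ge1$. Indirect diagonalization, as in the time--space tradeoffs for satisfiability~\cite{flmv05}, has given only fixed polynomial time bounds.

We prove the statement for some $a>1$. The hard language can be taken in the unambiguous subclass $\USPACE$ of $\NSPACE$, defined in Section~\ref{sec:prelims}.

\begin{theorem}[Main theorem]\label{thm:main}
There are constants $a>1$ and $\beta_0>0$ such that for every rational $\beta\in(0,\beta_0]$,
\[
 \USPACE[n^\beta]\not\subseteq\TISP[\poly(n),n^{a\beta}].
\]
\end{theorem}

The reason is that any time-efficient space bound for circuit evaluation can be improved.

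\begin{theorem}[Self-improvement]\label{thm:self}
Let $\alpha>0$ be rational. If size-$s$ circuits can be evaluated deterministically in time $2^{\polylog s}$ and space $\tO(s^\alpha)$, then they can be evaluated unambiguously in space $\tO(s^{\alpha/(1+\alpha)})$.
\end{theorem}

At $\alpha=1$ this gives the exponent $1/2$ of Theorem~\ref{thm:sqrt}. The new content is that every saving below $\alpha=1$ carries over. For planar circuits and one-tape machines, the classical square-root bounds of Lipton and Tarjan~\cite{lt80} and of Hopcroft and Ullman~\cite{hu68} provide such savings, and we obtain the following.

\begin{cor}\label{cor:cube}
Planar circuits of size $s$ can be evaluated unambiguously in space $\tO(s^{1/3})$. Every language decided in time $t(n)\ge n$ by a deterministic one-tape machine is in $\USPACE[\tO(t^{1/3})]$. If the tape is $d$-dimensional, the language is in $\USPACE[\tO(t^{d/(2d+1)})]$.
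\end{cor}

\begin{cor}\label{cor:cubic}
Some language in $\NSPACE[n]$, that is, some context-sensitive language, is not decided by any deterministic one-tape machine in time $O(n^{3-\epsilon})$ for any $\epsilon>0$.
\end{cor}

The best previous one-tape simulation we know is OpenAI's recent deterministic bound of $\tO(t^{2/5})$ space~\cite{openai26}, which gives the lower bound $n^{5/2-\epsilon}$. For $d$-dimensional tapes the classical exponent is $d/(d+1)$~\cite{loui81}.

Our simulation also trades space for time. The Cook--Mertz procedure enumerates all inputs to a block of the circuit, so giving it larger blocks does not make it faster. Williams~\cite{williams25} asked whether a tradeoff is possible, and we obtain one in the unambiguous model.

\begin{cor}\label{cor:tradeoff}
For every rational $\epsilon\in(0,1/2]$, size-$s$ circuits can be evaluated unambiguously in space $\tO(s^{1-\epsilon})$ and time $2^{\tO(s^\epsilon)}$ simultaneously.
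\end{cor}

These results have two limitations. First, our simulations use nondeterminism. We do not improve the deterministic bounds of Theorem~\ref{thm:sqrt}, and we do not know how to prove Theorem~\ref{thm:main} with $\SPACE$ in place of $\USPACE$. Second, the constants $a$ and $\beta_0$ are not explicit, because they depend on the true complexity of circuit evaluation.

\subsection{Technique outline}

Cut a topologically sorted circuit into $h=s/b$ slices of $b$ consecutive gates, as in~\cite{lw13,shalunov25}. Suppose each slice can be evaluated quickly in space $m=b^\alpha$, given oracle access to the values of earlier gates. We then have a \emph{tower} of $h$ oracle machines. Each uses space $m$ and asks short queries of the machines below it.

Depth-first evaluation keeps $h$ suspended work tapes and uses space $hm$, which gains nothing. The Cook--Mertz procedure reduces the cost of a suspended level to $O(\log b)$ bits. However, its registers must hold all $\Theta(b)$ inputs of a slice, so it cannot benefit from $m$ being smaller than $b$. We want space close to $m+h$. This is easy when the machines ask few queries.

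\begin{prop}
If each run in a tower asks at most $q$ queries, each of length $O(\log s)$, then the tower can be evaluated deterministically in space $O(m+h(q+\log s))$.
\end{prop}
\begin{proof}[Proof sketch]
When a machine asks a query, erase its work tape and remember only its arguments and the answers it has received so far. When the new answer arrives, rebuild the work tape by replaying the run. All levels share one tape of length $m$.
\end{proof}

A slice may read $\Theta(b)$ inputs, so this again costs $hq\ge s$. Our key lemma replaces $q$ by $\polylog q$.

\begin{lemma}[Tower evaluation (simplified)]
If each run in a tower asks at most $2^{\polylog s}$ queries, each of length $O(\log s)$, and $m,h\le\poly(s)$, then the tower can be evaluated unambiguously in space $\tO(m+h)$.
\end{lemma}

Balancing $b^\alpha$ against $s/b$ then gives Theorem~\ref{thm:self}.

To prove the lemma, we split a run at its midpoint configuration $y$. We cannot store $y$, since each of the $h$ levels would need its own copy. We also cannot recompute $y$ from inside the second half, since the recursion depths of the two halves would add. Instead, the second half \emph{guesses} $y$ afresh whenever it needs it. Each guess of value $v$ for bit $k$ increments a counter indexed by $(k,v)$. Before and after the second half, we recompute $y$ one bit at a time and add up the counters indexed by the pairs $(k,y_k)$. This sum grows by the number of correct bit guesses, so a single comparison audits all of the guesses.

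The recomputations of $y$ run beside the second half rather than inside it, so the recursion depth is only $\log q$ per level of the tower. The audit looks only at the \emph{change} in the counters, and then undoes that change. All $h$ levels can therefore share the same counters.

Several ingredients have well-known sources. Splitting at the midpoint is from Savitch~\cite{savitch70} and Bennett~\cite{bennett89}. Borrowing occupied registers and restoring them is the idea of catalytic computation~\cite{bckls14}, which also drives~\cite{cookmertz24} and its refinement by Henzinger, Pyne and Ragavan~\cite{hpr26}. Pyne, Sheffield and Wang~\cite{psw25} studied equality tests with such registers. Certifying many guesses by one aggregate is in the spirit of inductive counting~\cite{immerman88,szelepcsenyi88} and offline memory checking~\cite{begkn94}.

\subsubsection*{Outline}
Section~\ref{sec:prelims} fixes the models and defines towers. Section~\ref{sec:tower} proves the tower evaluation lemma. Section~\ref{sec:reduction} applies it to circuit evaluation and derives the main theorem and the corollaries. The appendices prove the classical algorithms for planar circuits and one-tape machines in the forms we need.

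\section{Preliminaries}\label{sec:prelims}

\paragraph{Models} Space-bounded machines have a read-only input, and only their work space is counted. We write $[k]=\{1,\dots,k\}$. The notation $\tO$ hides factors polylogarithmic in the circuit size $s$ or the running time $t$.

A nondeterministic procedure computes a value \emph{unambiguously} if exactly one of its paths does not reject, and that path outputs the value. Time and space bounds apply to all paths. The class $\USPACE[S]$ consists of the languages whose characteristic function can be computed unambiguously in space $O(S)$. Thus $\SPACE[S]\subseteq\USPACE[S]\subseteq\NSPACE[S]$.

A \emph{one-tape machine} has one writable tape with one head. Its input may be written on that tape or supplied on a separate read-only tape. On a $d$-dimensional tape, each step moves the head by at most one cell along one axis.

We use two standard results.

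\begin{theorem}[Space hierarchies~\cite{shl65,immerman88,szelepcsenyi88}]\label{thm:hier}
If $g$ is space-constructible and $\log n\le f(n)=o(g(n))$, then $\SPACE[g]\not\subseteq\SPACE[f]$ and $\NSPACE[g]\not\subseteq\NSPACE[f]$.
\end{theorem}

\begin{theorem}[See, e.g., \cite{pf79,shalunov25}]\label{thm:complete}
Every language in $\P$ has logspace-uniform circuits of polynomial size.
\end{theorem}

\paragraph{Circuits} We follow the formulation in~\cite{shalunov25}, in which the input bits are already substituted into the circuit.

\begin{define}[Circuit evaluation]
An instance of $\circeval$ is a list of $s$ gates. Each gate specifies a function $\bit^2\to\bit$ and two arguments, each of which is a constant bit or the index of an earlier gate. The task is to output the value of the last gate. All fields have fixed width, so an instance has length $n=\Theta(s\log s)$.
\end{define}

A circuit is \emph{planar} if the undirected graph formed by its gates and the wires between them is planar. For $i\le k$, the \emph{slice} $C[i,k]$ consists of gates $i,\dots,k$ of $C$, renumbered, with every reference to a gate before $i$ replaced by that gate's value. Its output is the value of gate $k$ in $C$. The class of all circuits and the class of planar circuits are both closed under taking slices.

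\paragraph{Towers} The following definition abstracts a sliced computation.

\begin{define}[Tower]\label{def:tower}
A \emph{tower} consists of a fixed deterministic oracle machine $P$, an input $x$, and positive integer parameters $N,h,m,\ell,R$, where $N\ge\max(2,|x|,h,m,\ell)$ and $m\ge\log N$. For each \emph{layer} $j\in[h]$ and \emph{address} $u\in[N]$, the run $P(x,j,u)$ outputs a bit $A_j(u)$, subject to the following conditions.
\begin{itemize}
 \item Each query is a pair $(j',u')\in[j-1]\times[N]$, and is answered by $A_{j'}(u')$.
 \item The run asks fewer than $2^\ell$ queries and uses at most $m$ bits of work space.
 \item The run never takes more than $R$ consecutive steps without asking a query.
\end{itemize}
\end{define}

A halting run cannot repeat a configuration, so we may assume $R\le2^{O(m)}$.

\section{Tower evaluation}\label{sec:tower}

The full form of the key lemma is as follows.

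\begin{lemma}[Tower evaluation]\label{lemma:tower}
Fix $P$. Given the input and parameters of a tower, a layer $j$ and an address $u$, the bit $A_j(u)$ can be computed unambiguously in space $O\bigl((m+h)\,\ell^2\log N\bigr)$ and time $2^{O(h\ell\log N)}R^{O(1)}$.
\end{lemma}

\begin{remark}
The shared counters are restored only on the one path that does not reject. The algorithm is therefore not catalytic in the usual sense, which requires restoration on every path.
\end{remark}

\paragraph{Symbols and indices} Throughout this section, $j$ is a layer and $u$ is an address. The length of a configuration of $P$ is $M=O(m)$, and $i,k\in[M]$ are positions in a configuration. The index $d\in\{0,\dots,\ell\}$ is a depth of the midpoint recursion. We put
\[
 n_d=(2M)^d\qquad\text{and}\qquad K=(2M)^\ell .
\]
Note that $Mn_{d-1}<K$ for $1\le d\le\ell$, and that $\log K=O(\ell\log N)$.

\subsection{Construction}

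\paragraph{Steps} Encode the configurations of $P$ on $x$, including the arguments $j$ and $u$, as strings in $\bit^M$. Choose the encoding so that the first bit of a halting configuration is its output. Let $z_{j,u}$ be the initial configuration of $P(x,j,u)$.

Wrong guesses can lead to arbitrary strings, so we define a step from every $z\in\bit^M$. Run $P$ from $z$ until it halts or asks a query. Give up if $z$ is not a configuration, if the run exceeds $m$ bits or $R$ steps, or if the query is not in $[j-1]\times[N]$. For $v\in\bit$, define $\ask_j(z)$ and $\nxt_j(z,v)$ as follows.
\begin{itemize}
 \item If $P$ asks the query $\kappa$, then $\ask_j(z)=\kappa$, and $\nxt_j(z,v)$ is the configuration after receiving the answer $v$.
 \item If $P$ halts, then $\ask_j(z)=\bot$, and $\nxt_j(z,v)$ is the halting configuration.
 \item If we give up, then $\ask_j(z)=\bot$ and $\nxt_j(z,v)=z$.
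\end{itemize}
Both functions can be computed without the oracle, in space $O(m)$ and time $\poly(N,R)$. Let $F_j(z)=\nxt_j(z,v)$, where $v$ is the true answer to $\ask_j(z)$, or $v=0$ if $\ask_j(z)=\bot$. Halting configurations are fixed by $F_j$, and a run asks fewer than $2^\ell$ queries. Hence
\begin{equation}\label{eq:answer}
 A_j(u)\text{ is the first bit of }F_j^{2^\ell}(z_{j,u}).
\end{equation}

\paragraph{Counters and sources} The algorithm has one global array of counters
\[
 T[e,k,v]\in\mathbb Z/K\mathbb Z\qquad(e\in[\ell],\ k\in[M],\ v\in\bit),
\]
shared by all layers and initially zero. We call $T[e,\cdot,\cdot]$ \emph{bank} $e$.

A \emph{source} $\rho$ is either an initial configuration $z_{j,u}$, represented by the pair $(j,u)$, or the index $e$ of a bank. A \emph{read} from $\rho$ produces a string $z\in\bit^M$ on a global scratch tape.
\begin{itemize}
 \item A read from $z_{j,u}$ produces $z_{j,u}$ and changes no counters.
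 \item A read from bank $e$ guesses $z$ nondeterministically, and adds $1$ to $T[e,k,z_k]$ for each $k\in[M]$.
\end{itemize}

\paragraph{Procedures} The procedure $\Get(j,u)$ calls $\Run(j,\ell,z_{j,u},1)$ and returns the result. The call $\Run(j,d,\rho,i)$ is meant to return bit $i$ of $F_j^{2^d}(z)$, where $z$ is the string supplied by $\rho$. Whenever $\rho$ is a bank, its index will be greater than $d$.

For $d=0$, the procedure reads a string $z$ from $\rho$. It computes $\kappa=\ask_j(z)$ and, for both $v\in\bit$, the $i$th bit $c_v$ of $\nxt_j(z,v)$. It keeps only $\kappa,c_0,c_1$ and releases the scratch tape. If $\kappa=\bot$ it returns $c_0$. Otherwise it sets $v\gets\Get(\kappa)$ and returns $c_v$.

For $d\ge1$, the procedure has a local variable $\sigma\in\mathbb Z/K\mathbb Z$, initially $0$, and takes four steps.
\begin{enumerate}
 \item For $k=1,\dots,M$: set $v\gets\Run(j,d-1,\rho,k)$, and then $\sigma\gets\sigma-T[d,k,v]$.
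 \item Set $c\gets\Run(j,d-1,d,i)$. The source of this call is bank $d$.
 \item For $k=1,\dots,M$: set $v\gets\Run(j,d-1,\rho,k)$, then $\sigma\gets\sigma+T[d,k,v]$, and then $T[d,k,v]\gets T[d,k,v]-n_{d-1}$.
 \item If $\sigma\ne Mn_{d-1}$, reject. Otherwise return $c$.
\end{enumerate}
A rejection ends the entire computation path.

\subsection{Analysis}

Call a layer $j$ \emph{good} if the following holds for every address $u$ and \emph{every} initial content of the counters: $\Get(j,u)$ has exactly one non-rejecting path, this path returns $A_j(u)$, and it leaves all counters as it found them. We show by induction that every layer is good. Fix $j$, and assume that all lower layers are good.

The \emph{own reads} of a call $\Run(j,d,\rho,i)$ are its reads from $\rho$, including those made by its recursive calls in layer $j$. They exclude everything done inside nested calls to $\Get$.

The next claim has two parts. The first limits the damage done by wrong guesses, and the second describes what happens when the guesses are consistent.

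\begin{claim}\label{claim:run}
Let $\rho$ be an initial configuration or a bank of index greater than $d$. The call $\Run(j,d,\rho,i)$, started with arbitrary counters, has the following properties.
\begin{enumerate}[(a)]
 \item Every non-rejecting path makes exactly $n_d$ own reads. Its net effect on the banks of index greater than $d$ consists exactly of the increments made by those reads.
 \item Let $z$ be any string that a read from $\rho$ can produce. Exactly one non-rejecting path has all of its own reads equal to $z$. This path returns bit $i$ of $F_j^{2^d}(z)$ and leaves banks $1,\dots,d$ as it found them.
\end{enumerate}
\end{claim}

\begin{proof}
We use induction on $d$. If $d=0$, there is one own read. Whatever string it produces, any nested call to $\Get$ is to a lower layer. That call has a unique non-rejecting path, returns the true answer, and has no net effect on any bank. Both parts follow. Now let $d\ge1$.

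\emph{Part (a).} Steps 1 and 3 make $2M$ calls with source $\rho$. By induction, each makes $n_{d-1}$ own reads, and has no other net effect on banks of index at least $d$. The call in step 2 has source $d\ne\rho$, so among those banks it changes only bank $d$. The subtractions in step 3 also change only bank $d$. Since $2Mn_{d-1}=n_d$, part (a) follows.

\emph{Part (b).} Put $y=F_j^{2^{d-1}}(z)$, and consider only paths on which all own reads equal $z$. By induction, each call in steps 1 and 3 has exactly one non-rejecting path of this kind, whatever the counters hold when it starts. On that path the $k$th call returns $y_k$ and restores banks $1,\dots,d-1$. By (a), it also has no net effect on bank $d$. So if $T_0$ denotes the initial counters, then after step 1
\[
 \sigma=-\sum_{k=1}^M T_0[d,k,y_k].
\]

Now take \emph{any} non-rejecting path of the call in step 2. Its guesses may be wrong, and it may leave banks $1,\dots,d-1$ in any state. By (a), however, it makes exactly $n_{d-1}$ reads from bank $d$, and its net effect on bank $d$ comes only from those reads. Let $g_k$ be the number of them whose $k$th bit is $y_k$. Then $0\le g_k\le n_{d-1}$, and after step 2
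\[
 T[d,k,y_k]=T_0[d,k,y_k]+g_k .
\]
The calls in step 3 still return the bits of $y$, because the induction hypothesis holds for arbitrary counters. Each counter $T[d,k,y_k]$ is added to $\sigma$ before it is decreased. Thus, at step 4,
\[
 \sigma\equiv\sum_{k=1}^M g_k\pmod K .
\]
The sum lies between $0$ and $Mn_{d-1}<K$. The test therefore passes if and only if $g_k=n_{d-1}$ for every $k$, which means that every own read of the call in step 2 equals $y$.

By (b) at depth $d-1$, exactly one non-rejecting path of step 2 has this property. It returns bit $i$ of $F_j^{2^{d-1}}(y)=F_j^{2^d}(z)$ and restores banks $1,\dots,d-1$. In bank $d$ it adds $n_{d-1}$ to each counter $T[d,k,y_k]$ and changes nothing else, and step 3 undoes these additions. This proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:tower}]
We check correctness and then the resource bounds.
\begin{description}
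 \item[Correctness] In the call $\Run(j,\ell,z_{j,u},1)$, every own read produces $z_{j,u}$. By Claim~\ref{claim:run}(b), the call has exactly one non-rejecting path, and this path restores all $\ell$ banks. By~\eqref{eq:answer} it returns $A_j(u)$. Hence layer $j$ is good. The induction starts at layer $1$, which makes no nested calls to $\Get$.

 \item[Space] There are $2\ell M$ counters of $O(\ell\log N)$ bits each. The scratch tape has length $O(m)$ and is never in use across a recursive call. On every path, $d$ decreases within a layer and each nested $\Get$ moves to a lower layer. So the stack has $O(h\ell)$ frames. A frame holds $\sigma$, a constant number of indices and bits, and possibly a query, for a total of $O(\ell\log N)$ bits. The space is $O((m+h)\ell^2\log N)$.

 \item[Time] One call to $\Get$ makes at most $(2M+1)^\ell$ calls of depth $0$ in its own layer, and each of these makes at most one nested call to $\Get$. Every path thus makes $2^{O(h\ell\log N)}$ calls in all. Each call does $\poly(N,R)$ work outside its recursive calls.\qedhere
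\end{description}
\end{proof}

\section{Circuit evaluation reduction}\label{sec:reduction}

We first prove a general form of Theorem~\ref{thm:self}.

\begin{theorem}\label{thm:slice}
Let $\mathcal C$ be a class of circuits closed under taking slices, and let $\alpha>0$ be rational. Suppose a deterministic algorithm evaluates the size-$s$ circuits in $\mathcal C$ in time $2^{\polylog s}$ and space $\tO(s^\alpha)$. Then, given $C\in\mathcal C$ of size $s$ and $b\in[s]$, the output of $C$ can be computed unambiguously in space $\tO(b^\alpha+s/b)$ and time $2^{\tO(s/b)}$.
\end{theorem}

\begin{proof}
Let $h=\lceil s/b\rceil$. For $j\in[h]$, let block $j$ consist of gates $(j-1)b+1$ through $\min(jb,s)$. We build a tower on the input $x=(C,b)$ in which $A_j(u)$ is the value of gate $u$ if $u$ is in block $j$, and is $0$ otherwise.

For $u$ in block $j$, the machine $P(x,j,u)$ runs the given algorithm on the slice $C[(j-1)b+1,u]$. This slice belongs to $\mathcal C$ and has at most $b$ gates. The machine does not write it down. When the algorithm reads a bit of its input, $P$ computes that bit from $C$ in space $O(\log s)$. This takes at most one query, for the value of a gate in an earlier block. By induction on $j$, the outputs are as claimed.

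We may take $N=\poly(s)$, $m=\tO(b^\alpha)$, $\ell=\polylog s$ and $R=2^{\polylog s}$. The output of $C$ is $A_h(s)$, and Lemma~\ref{lemma:tower} gives the bounds.
\end{proof}

Taking $b=\lceil s^{1/(1+\alpha)}\rceil$ proves Theorem~\ref{thm:self}. Ordinary gate-by-gate evaluation satisfies the hypothesis with $\alpha=1$, so taking $b=\lceil s^{1-\epsilon}\rceil$ proves Corollary~\ref{cor:tradeoff}.

\begin{remark}
In Corollary~\ref{cor:tradeoff}, the space times the logarithm of the time is $\tO(s)$. Savitch's construction turns a nondeterministic algorithm with space $S$ and time $\tau$ into circuits of depth $O(S\log\tau)$. Reducing the product to $s^{1-\delta}$ would therefore improve the depth bound $O(s/\log s)$ of Paterson and Valiant~\cite{pv76} by a polynomial factor.
\end{remark}

\subsection{The separation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[
 \alpha^*=\inf\{\alpha>0:\circeval\in\TISP[\poly(n),n^\alpha]\}.
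\]
Gate-by-gate evaluation shows that $0\le\alpha^*\le1$. We distinguish two cases.

\emph{Case 1: $\alpha^*=0$.} By Theorem~\ref{thm:complete}, each language in $\P$ reduces in logarithmic space to instances of $\circeval$ of polynomial length. Since $\circeval\in\SPACE[n^\alpha]$ for every $\alpha>0$, space-efficient composition gives $\P\subseteq\SPACE[n^\epsilon]$ for every $\epsilon>0$. For any rational $\beta>0$, Theorem~\ref{thm:hier} gives a language in $\SPACE[n^\beta]$ that is not in $\SPACE[n^{\beta/2}]$. This language is in $\USPACE[n^\beta]$ and is not in $\P$. So the theorem holds with any $a$ and $\beta_0$.

\emph{Case 2: $\alpha^*>0$.} Choose a rational $\beta_0$ and then a constant $a>1$ such that
\[
 \frac{\alpha^*}{1+\alpha^*}<\beta_0<a\beta_0<\alpha^* .
\]
By continuity there is a rational $\alpha>\alpha^*$ with $\alpha/(1+\alpha)<\beta_0$. By the definition of $\alpha^*$, size-$s$ circuits can be evaluated deterministically in polynomial time and space $\tO(s^\alpha)$. Well-formedness of an instance can be checked in logarithmic space, so Theorem~\ref{thm:self} yields
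\[
 \circeval\in\USPACE[n^{\beta_0}].
\]
On the other hand, $a\beta_0<\alpha^*$ gives
\[
 \circeval\notin\TISP[\poly(n),n^{a\beta_0}].
\]

For a rational $\beta\le\beta_0$, let $L_\beta$ be $\circeval$ with each instance of length $n$ padded to length $\lceil n^{\beta_0/\beta}\rceil$. Then $L_\beta\in\USPACE[n^\beta]$. Suppose that $L_\beta\in\TISP[\poly(n),n^{a\beta}]$. Running that algorithm while simulating the padding with a counter would put $\circeval$ in $\TISP[\poly(n),n^{a\beta_0}]$, a contradiction.
\end{proof}

\begin{remark}
If $\alpha^*>1/2$, then Theorem~\ref{thm:sqrt} already gives the separation, with a hard language in deterministic space. Theorem~\ref{thm:self} is what handles the range $0<\alpha^*\le1/2$.
\end{remark}

\subsection{Planar circuits and one-tape machines}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
By Lemma~\ref{lemma:planar} in Appendix~\ref{app:planar}, planar circuits satisfy the hypothesis of Theorem~\ref{thm:slice} with $\alpha=1/2$. Taking $b=\lceil s^{2/3}\rceil$ gives space $\tO(s^{1/3})$.

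Now fix a one-tape machine with a $d$-dimensional tape, and let it stay in place after halting. Suppose first that we are given a time bound $t\ge n$. A configuration reached within $2t$ steps consists of the state, the head positions, and the cells within distance $2t$ of the origin. Its bits can be indexed by $[N]$ for some $N=\poly(t)$.

Let $b\le t$ and $h=\lceil t/b\rceil+1$. Define $A_j(u)$ to be bit $u$ of the configuration after $(j-1)b$ steps. Layer $1$ is computed directly from the input. By Lemma~\ref{lemma:tape} in Appendix~\ref{app:tape}, each later layer is computed from the previous one in time $\poly(t)$ and space $O(b^{d/(d+1)}\log t)$. This is a tower with $\ell=O(\log t)$. Lemma~\ref{lemma:tower} lets us read the state in layer $h$ unambiguously in space
\[
 \tO\bigl(b^{d/(d+1)}+t/b\bigr).
\]
For $b=\lceil t^{(d+1)/(2d+1)}\rceil$, this is $\tO(t^{d/(2d+1)})$.

If no time bound is given, try $t=n,2n,4n,\dots$ until the state in layer $h$ is a halting state. Each trial has exactly one non-rejecting path, so the whole procedure is unambiguous. The last bound tried is at most $2t(n)$.
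\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
By Theorem~\ref{thm:hier}, some language in $\NSPACE[n]$ is not in $\NSPACE[n/\log n]$. We may assume $\epsilon<1$. By Corollary~\ref{cor:cube}, every language decided in one-tape time $O(n^{3-\epsilon})$ is in $\NSPACE[\tO(n^{1-\epsilon/3})]$, which is contained in $\NSPACE[n/\log n]$.
\end{proof}

\appendix

\section{Planar circuits in quasipolynomial time}\label{app:planar}

The next lemma is the separator pebbling strategy of Lipton and Tarjan~\cite{lt80}. We include a proof because the separators must also be found in small space.

\begin{lemma}\label{lemma:planar}
Planar circuits of size $s$ can be evaluated deterministically in space $O(\sqrt s)$ and time $2^{O(\log^3s)}$.
\end{lemma}

\begin{proof}
We use the following fact~\cite{lt79,thorup04}. In a connected planar graph on $v$ vertices with a rooted spanning tree, there are three tree paths starting at the root whose removal leaves components of at most $v/2$ vertices each.

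\emph{One separator.} Let $H$ be a connected planar graph on $v$ vertices. Take the breadth-first tree rooted at the least vertex, in which the parent of a vertex is its least neighbor in the previous level. Take the first triple of paths with the property above. Let $\mu$ be the first level such that levels $0,\dots,\mu$ contain at least half of the vertices. Let $\lambda_0\le\mu\le\lambda_1$ be the nearest levels with at most $\sqrt v$ vertices, where levels outside the tree count as empty. Fewer than $\sqrt v$ levels lie strictly between $\lambda_0$ and $\lambda_1$.

Let $X(H)$ consist of levels $\lambda_0$ and $\lambda_1$, together with the vertices of the three paths that lie strictly between them. Then $|X(H)|\le5\sqrt v$. A component of $H-X(H)$ lies entirely before level $\lambda_0$, entirely after level $\lambda_1$, or between them and disjoint from the three paths. In each case it has at most $v/2$ vertices. Distances, and hence component sizes, can be computed in space $O(\log^2s)$~\cite{savitch70}. Trying all triples of path endpoints, we can therefore decide membership in $X(H)$ in space $O(\log^2s)$, given access to $H$.

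\emph{The decomposition.} Let $G_1$ be the graph of the circuit. Obtain $G_{i+1}$ by deleting $X(H)$ from each component $H$ of $G_i$. Components of $G_i$ have at most $s/2^{i-1}$ vertices, so there are $O(\log s)$ nonempty stages. By composition, all of these graphs and separators can be computed on demand in space $O(\log^3s)$, and hence in time $2^{O(\log^3s)}$.

\emph{Evaluation.} For a gate $g$ of $G_i$, let $H_1\supseteq\dots\supseteq H_i$ be the components containing $g$ in $G_1,\dots,G_i$. The procedure $\Eval(i,g)$ returns the value of $g$. It assumes that, for every $i'<i$, the values of the gates of $X(H_{i'})$ that precede $g$ are stored.

The procedure goes through the gates $z\le g$ of $X(H_i)$ in increasing order, computing and storing their values. An argument $p$ of $z$ that is not a constant is of one of two kinds.
\begin{itemize}
 \item It lies in $X(H_{i'})$ for some $i'\le i$. Since $p<z\le g$, its value is already stored.
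 \item It lies in $H_i-X(H_i)$. Then we call $\Eval(i+1,p)$, whose assumption holds.
\end{itemize}
After this loop, the value of $g$ is either stored or is obtained from $\Eval(i+1,g)$. The procedure erases what it stored and returns that value. The output of the circuit is $\Eval(1,s)$.

Stored values are kept as bit strings in the order of the separators, so gate names need not be stored with them. The total space is $\sum_iO(\sqrt{s/2^i})+O(\log^3s)=O(\sqrt s)$. The recursion has depth $O(\log s)$ and branching $O(\sqrt s)$, which gives the time bound.
\end{proof}

\section{One-tape machines in polynomial time}\label{app:tape}

The next lemma is a version of the classical crossing-sequence simulation~\cite{hu68,loui81,ll90}, started from a configuration given by an oracle.

\begin{lemma}\label{lemma:tape}
Fix a deterministic one-tape machine with a $d$-dimensional tape. Let $b\le t$, and suppose we have an input of length at most $t$ and oracle access to a configuration reached within $2t$ steps. Any specified bit of the configuration $b$ steps later can be computed deterministically in time $\poly(t)$ and space $O(b^{d/(d+1)}\log t)$.
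\end{lemma}

\begin{proof}
Let $r=\lceil b^{1/(d+1)}\rceil$. For an offset $o\in\{0,\dots,r-1\}$, tile the tape with cubes of side $r$, shifted by $(o,\dots,o)$. Each step crosses between two tiles for at most one value of $o$. So for some offset, the next $b$ steps include at most $b/r$ crossings. We try the offsets in turn, and abandon an offset as soon as it exceeds this number.

The simulation stores the contents of one tile and a log. The log records the step number, the state and all head positions, at the start and after each crossing. Whenever the head enters a tile, we rebuild that tile. To do so, we load its initial contents from the oracle and replay, in order, each earlier visit to it. The log gives the beginning and end of each visit, and a visit reads no writable cell outside the tile. After $b$ steps we know the state and the head positions, and one more rebuilding gives any requested cell.

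The time is polynomial. The space is $O(r^d+(1+b/r)\log t)=O(b^{d/(d+1)}\log t)$.
\end{proof}

\end{document}
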